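\documentclass[10pt]{amsart}

\usepackage[english]{babel}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{num}[thm]{}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{thm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\unit}{\mathbf 1}
\newcommand{\on}{\ \mathrm{on}\ }
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
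\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Around the graph of Frobenius]{Around the graph of Frobenius:\\
infinite Chow groups modulo $p$ over $\Fbar$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every prime $p$, we construct smooth projective unirational threefolds $X$
over $\Fbar$ such that $CH^2(X)/p$ and the $p$-torsion of $CH^2(X)$ are infinite.
In fact, the group of points of any connected commutative unipotent group is a
quotient of such a Chow group. The proof rests on a Gysin morphism with values
in a generalized Jacobian. For $p\geq 5$, the same geometry yields a strongly
dualizable motive over a curve whose closed fibres all vanish although its
geometric generic fibre does not.
\end{abstract}

\maketitle

\section*{Introduction}

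One of the oldest facts about algebraic cycles is the theorem of the base: on a
smooth projective variety $X$ over an algebraically closed field, divisor classes
form an extension of a finitely generated group by the points of an abelian
variety. Consequently, multiplication by a prime $\ell$ on $CH^1(X)$ has finite
kernel and finite cokernel. The same is true for zero-cycles, by the theorem of
Roitman and Milne (\cite{Mil}). In both cases $\ell$ may be the characteristic.

For cycles of codimension $2$, the kernel and the cokernel have had different
histories. Merkurjev and Suslin proved that the kernel $CH^2(X)[\ell]$ is finite
when $\ell$ is invertible in the base field (\cite{MS}). Schoen discovered that
the cokernel $CH^2(X)/\ell$ can be infinite (\cite{Sch02}). His example and the
later ones depend on a degeneration of the variety or of its cycles along a
valuation of the base field. The field $\Fbar$ has no non-trivial valuation and,
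to our knowledge, no smooth projective variety over it was known to have an
infinite Chow group modulo a prime.

These questions bear directly on Voevodsky's motives. In \cite{Deg}, D\'eglise
deduces Poincar\'e duality from the Gysin morphism, with integral coefficients
over any perfect field, so that morphisms between motives of smooth projective
varieties are Chow groups. One would like to know whether motives with finite
coefficients over $\Fbar$ share two basic properties of constructible sheaves:
that groups of morphisms are finite, and that the vanishing of an object can be
read at closed points. We show that both fail for $p$-torsion coefficients. Our
main result is the following (see Theorem \ref{thm:unirational}):

\begin{thmA}
Let $p$ be any prime and $k=\Fbar$.
\begin{enumerate}
\item For every connected commutative unipotent algebraic group $G$ over $k$,
there exist a smooth projective unirational threefold $X$ over $k$ and a
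surjective homomorphism
$$
CH^2(X)\longrightarrow G(k).
$$
In particular, $CH^2(X)/p$ is infinite when $G\neq 0$.
\item For every $n\geq 1$, there exists such a threefold for which both $CH^2(X)$
and the Griffiths group $\Griff^2(X)$ contain an infinite direct sum of copies of
$\ZZ/p^n$.
\end{enumerate}
\end{thmA}

\noindent The threefolds are explicit. For $p$ odd, they are smooth projective
models of
$$
y^2=x(x-1)(x-t^{q}),\qquad y'^2=x'(x'-1)(x'-t^{q'}),
$$
where $q$ and $q'$ are suitable powers of $p$. We also obtain the following facts:
\begin{itemize}
\item the finiteness theorem of Merkurjev and Suslin fails for $\ell=p$ over every
algebraically closed field of characteristic $p$ (Cor. \ref{cor:codim});
\item in dimension $d$, examples exist in every codimension $2\leq i\leq d-1$,
that is, whenever the classical theorems allow it (Cor. \ref{cor:codim});
\item every threefold over $\Fbar$ becomes an example after a purely inseparable
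alteration (Cor. \ref{cor:insep});
\item for a fixed threefold $X$ over $\FF_p$, the group $CH^2(X_{\FF_q})/p$ can
have at least $q$ elements for every power $q$ of $p$ (Cor. \ref{cor:finite}).
\end{itemize}

The idea of the proof is as follows. Let $X$ be fibred over a curve $B$ and let
$L$ be a line bundle on $X$. Intersection with $L$, followed by the direct image,
maps $CH^2(X)$ to $\Pic(B)$. Suppose that $L$ is a sufficiently high $p$-th power
above a non-reduced divisor $D$ of $B$. Then, modulo $p^n$, this map can be refined
so as to take its values in the Picard group with modulus $\Pic(B,D)$, which has a
unipotent part. To make the refined map surjective, it is enough to find in almost
every closed fibre a curve on which the degree of $L$ is prime to $p$.

The graph of an iterate of Frobenius in a family of elliptic curves meets both
requirements. It is divisible by a power of $p$ on a supersingular fibre. On an
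ordinary fibre which is defined over a finite field, it divides an endomorphism of
trace prime to $p$. We thus obtain $\Pic(B,D)/p^n$ as a quotient of the Chow group
of a threefold, for \emph{every} curve $B$ and \emph{every} modulus $D$
(Th. \ref{thm:main} and Ex. \ref{ex:exist}).

The contrast between the two kinds of fibres also answers the second question
(see Theorem \ref{thm:fibres}):

\begin{thmB}
Let $p\geq 5$. There exist a smooth connected affine curve $S$ over $\Fbar$ and a
strongly dualizable motive $M$ over $S$, with coefficients in $\FF_p$, which
vanishes at every closed point of $S$ and which is non-zero over every extension
of the function field of $S$.\footnote{The point is that $M$ survives over every
extension. If $S'\to S$ is a connected \'etale double cover, the complex
$\unit\to M_S(S')\to\unit$ with coefficients in $\FF_2$ (compare \cite{BG}) is
non-zero and has trivial closed fibres, but it vanishes over $S'$.}
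\end{thmB}

The method is specific to the prime $p$. It does not decide whether $CH^i(X)/\ell$
is finite over $\Fbar$ for $\ell\neq p$. It is compatible with the conjecture that
Chow groups over a finite field are finitely generated, and shows only that the
number of generators cannot be bounded under extension of that field. We do not
address the integral duality of open varieties, which \cite{Deg} records under
resolution of singularities.

\subsubsection*{Plan of the paper}

Section 1 constructs the Gysin morphism with modulus. As the modulus is not
reduced, we use $K$-theory in place of motivic cohomology. In section 2, we apply
it to the graph of Frobenius, over any algebraic extension of $\FF_p$. Section 3
gives the unirational examples, the proof of Theorem A and its corollaries.
Section 4 proves Theorem B and is independent of sections 1 and 3.

\subsubsection*{Earlier work}

After Schoen's example, infinite Chow groups modulo every prime were found over
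$\mathbb C$ by Totaro (\cite{Tot}), and modulo almost every prime over
$\overline{\QQ}$ by Scavia (\cite{Sca}). Schreieder found infinite $2$-torsion in
complex Griffiths groups of codimension $3$ (\cite{Schr}).

Over a finite field, the torsion of $CH^2$ is finite (\cite{CTSS}). Over an
algebraically closed field of characteristic $p$, Gros and Suwa compare its
$p$-primary part with logarithmic de Rham--Witt cohomology (\cite{GS}). That
cohomology may contain the points of a unipotent group, so the comparison gives no
finiteness statement in general. The $p$-primary part of Griffiths groups over
$\Fbar$ is also the part left undetermined in \cite{GJ}. In characteristic $0$,
the group $\Griff^2$ of a unirational variety is finite, as follows from the work
of Bloch and Srinivas (\cite{BS}); we use their decomposition of the diagonal in
section 3.2.

The cycles we use are graphs of isogenies which exist only in special fibres. They
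are variants of the complex multiplication cycles of Schoen (\cite{Sch86}), who
also studied Griffiths groups over $\Fbar$ by $\ell$-adic methods (\cite{Sch95}).
What is added here is the invariant which detects them modulo $p$.

\section*{Notations and conventions}

We fix a prime $p$ and an algebraic extension $k$ of $\FF_p$. In sections 3 and 4,
$k=\Fbar$. In sections 1 to 3, a \emph{base curve} is a smooth projective connected
$k$-scheme of dimension $1$.

For an abelian group $G$ and an integer $N$, we write $G[N]$ and $G/N$ for the
kernel and the cokernel of multiplication by $N$. We let $W_n$ be the additive
group of Witt vectors of length $n$.

If $X$ is smooth and projective over an algebraically closed field, $\Griff^2(X)$
is the group of numerically trivial cycles of codimension $2$ modulo algebraic
equivalence.\footnote{One may replace numerical equivalence by homological
equivalence for $\ZZ_\ell$-cohomology, $\ell\neq p$. This does not change the
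$p$-primary torsion subgroup.}

We denote by $K(Y)$ the non-connective $K$-theory spectrum of perfect complexes on
a scheme $Y$, and by $K(Y\on Z)$ its version with supports in a closed subset $Z$
(\cite{TT}). We use resolution of singularities for threefolds in the following
form (\cite{CP}): an integral projective threefold over $k$ admits a projective
birational morphism from a smooth threefold which is an isomorphism over the
regular locus.

\tableofcontents

\section{A Gysin morphism with modulus}

\subsection{Relative groups}

\begin{num}\label{num:pic}
Let $B$ be a base curve. A \emph{modulus} on $B$ is a non-zero effective divisor
$D$, considered as a closed subscheme. We let $\Pic(B,D)$ be the group of
isomorphism classes of line bundles on $B$ equipped with a trivialization over $D$.
A closed point $b\notin D$ has a class $[b]$, that of $\cO(b)$ trivialized by its
canonical section.

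For any dense open subset $U$ of $B-D$, the classes $[b]$ with $b\in U$ generate
$\Pic(B,D)$. Indeed, a line bundle is free over the semi-local ring of the finite
set $B-U$, and one can choose a generator which lifts the given trivialization. The
divisor of this rational section is supported in $U$ and has the required class.

Let $c:B'\to B$ be a finite surjective morphism of base curves and put
$D'=D\times_BB'$. The norm of line bundles defines a homomorphism
$$
c_*:\Pic(B',D')\longrightarrow\Pic(B,D),
$$
and $c_*[b']=[k(b'):k(b)]\cdot[b]$ if $b=c(b')\notin D$.
\end{num}

\begin{df}
Let $D$ be a modulus on $B$ and $Y$ be a projective $B$-scheme. Put
$Y_D=Y\times_BD$. We let $K(Y,D)$ be the homotopy fibre of the restriction
$K(Y)\to K(Y_D)$. For an integer $N\geq 1$, we write $K_i(Y,D;\ZZ/N)$ for the
homotopy groups of the cofibre of multiplication by $N$ on $K(Y,D)$.
\end{df}

The spectrum $K(Y,D)$ is a module over $K(Y)$. Hence $K_0(Y,D;\ZZ/N)$ is a module
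over $K_0(Y)$. If $b\notin D$ is a closed point, a perfect complex supported on the
fibre $Y_b$ restricts to zero on $Y_D$. This gives a canonical map
$$
\sigma_b:K(Y\on Y_b)\longrightarrow K(Y,D).
$$
For a perfect complex $Q$ on $B$ supported at $b$, we let $\chi_b(Q)$ be the
alternating sum of the lengths of its cohomology sheaves.

\begin{lm}\label{lm:det}
There is a homomorphism
$$
\det:K_0(B,D;\ZZ/N)\longrightarrow\Pic(B,D)/N
$$
which sends the class of $\sigma_b(Q)$ to $\chi_b(Q)\cdot[b]$, for every closed
point $b\notin D$ and every perfect complex $Q$ supported at $b$.
\end{lm}

\begin{proof}
The graded determinant of perfect complexes (\cite{KM}) is a map of infinite loop
spaces from $K$-theory to the groupoid of graded line bundles, and it commutes with
pullbacks. Taking homotopy fibres of the restriction from $B$ to $D$, we get a
homomorphism $K_0(B,D)\to\Pic(B,D)$. The map $\chi_b$ identifies $K_0(B\on b)$ with
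$\ZZ$. A generator is the complex $\cO(-b)\to\cO$, whose determinant is $\cO(b)$
with its canonical trivialization off $b$. So this homomorphism has the stated
values.

It remains to see that $K_0(B,D;\ZZ/N)=K_0(B,D)/N$, that is, that $K_{-1}(B,D)$ has
no $N$-torsion. As $B$ is regular, $K_{-1}(B)=0$. Thus $K_{-1}(B,D)$ is the cokernel
of $K_0(B)\to K_0(D)$. If $D$ has $s$ points, then $K_0(D)=\ZZ^s$ and the image of
$K_0(B)$ is the diagonal. The cokernel is free.
\end{proof}

\subsection{Construction}

\begin{num}\label{num:push}
Let $\pi:Y\to B$ be a flat projective morphism. The functor $R\pi_*$ preserves
perfect complexes and, by flatness, it commutes with the restriction to $D$
(\cite[\S 3]{TT}). It therefore induces a Gysin morphism
$$
\pi_*:K(Y,D)\longrightarrow K(B,D).
$$
It also induces a map $\pi_*:K(Y\on Y_b)\to K(B\on b)$, and
$\pi_*\sigma_b=\sigma_b\pi_*$.
\end{num}

\begin{prop}\label{prop:gysin}
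With the above notations, let $\xi\in K_0(Y)$ be a class whose restriction to $Y_D$
belongs to $N\cdot K_0(Y_D)$.

Then there exists a homomorphism
$$
\rho_\xi:K_0(Y)\longrightarrow\Pic(B,D)/N
$$
such that, for every closed point $b\notin D$ and every perfect complex $P$ on $Y$
supported on $Y_b$,
\begin{equation}\label{eq:vertical}
\rho_\xi(P)=\chi_b\big(\pi_*(P\cdot\xi)\big)\cdot[b].
\end{equation}
\end{prop}

\begin{proof}
Consider the exact sequence
$$
K_0(Y,D;\ZZ/N)\longrightarrow K_0(Y;\ZZ/N)\longrightarrow K_0(Y_D;\ZZ/N).
$$
By assumption, the image of $\xi$ in the middle group goes to zero on the right. We
choose a lift $\tilde\xi$ in the left hand group and put
$$
\rho_\xi(\alpha)=\det\pi_*(\alpha\cdot\tilde\xi).
$$
This is additive in $\alpha$.

Let $P$ be supported on $Y_b$. The tensor product with $P$ takes perfect complexes
on $Y$ to complexes supported on $Y_b$, and is the zero functor on $Y_D$. Hence
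multiplication by $P$ on $K(Y,D)$ is the composite
$$
K(Y,D)\longrightarrow K(Y)\xrightarrow{\ P\otimes-\ }K(Y\on Y_b)
\xrightarrow{\ \sigma_b\ }K(Y,D).
$$
It follows that $P\cdot\tilde\xi$ is the reduction modulo $N$ of
$\sigma_b(P\cdot\xi)$. Formula \eqref{eq:vertical} now results from Paragraph
\ref{num:push} and Lemma \ref{lm:det}.
\end{proof}

\begin{rem}
The map $\rho_\xi$ may depend on the lift $\tilde\xi$. Its values on complexes
supported on a fibre do not, and these are the only ones we shall compute.
\end{rem}

\section{The graph of Frobenius}

\subsection{Ordinary and supersingular fibres}

\begin{num}\label{num:L}
Let $E$ be an elliptic curve over an $\FF_p$-scheme $S$ and let $r\geq 0$. We denote
by $E^{(r)}$ the pullback of $E$ along the $r$-th power of the absolute Frobenius of
$S$, and by $F^r:E\to E^{(r)}$ the relative Frobenius isogeny. Let $\cP$ be the
Poincar\'e bundle on $E^{(r)}\times_SE^{(r)}$. We put
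$$
A_r(E)=E\times_SE^{(r)},\qquad L_r(E)=(F^r\times 1)^*\cP.
$$
The abelian scheme $A_r(E)$ and its line bundle $L_r(E)$ commute with arbitrary base
change on $S$.

Suppose $S$ is the spectrum of a field. We normalize the sign so that $\cP$ is the
bundle of the sum of the two axes minus the diagonal. The line bundle
$(u\times 1)^*\cP$ depends additively on the homomorphism $u:E\to E^{(r)}$. Given two
such homomorphisms $u$ and $v$, with duals $\hat u$ and $\hat v$, one has
\begin{equation}\label{eq:degree}
\deg\,(u,v)^*\cP=\deg u+\deg v-\deg(u-v)=\hat vu+\hat uv,
\end{equation}
where the last endomorphism of $E$ is an integer. For these facts, and for the
characterizations of ordinary and supersingular curves used below, see
\cite[chap. 2]{KaM} and \cite[chap. III and V]{Sil}.
\end{num}

\begin{lm}\label{lm:fibres}
Let $E$ be an elliptic curve over a field $\kappa$ which is algebraic over $\FF_p$.
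Let $n\geq 1$ and $r=2n+2$.
\begin{enumerate}
\item \emph{(Supersingular case)} If $E$ is supersingular, the class $[L_r(E)]-1$ is
divisible by $p^n$ in $K_0(A_r(E))$.
\item \emph{(Ordinary case)} If $E$ is ordinary, there is an elliptic curve
$\Gamma\subset A_r(E)$ on which the degree of $L_r(E)$ is prime to $p$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) Put $m=p^{n+1}$. Multiplication by $m$ on $E$ is purely inseparable of degree
$p^r$. Hence $F^r=mu$ for an isomorphism $u:E\to E^{(r)}$, and $L_r(E)$ is the $m$-th
power of $(u\times 1)^*\cP$. Write the class of the latter bundle as $1+\nu$. On a
smooth surface, the cube of a class of rank zero vanishes. Thus
$$
[L_r(E)]-1=m\,\nu+\binom m2\nu^2,
$$
and both coefficients are divisible by $p^n$.

(2) The curve $E$ descends to a finite subfield of $\kappa$, with $p^s$ elements. Let
$m\geq r$ be a multiple of $s$. Then $E^{(m)}$ is identified with $E$, and
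$\varphi=F^m$ is an endomorphism of $E$ which factors as
$$
E\xrightarrow{\ F^r\ }E^{(r)}\xrightarrow{\ \psi\ }E.
$$
Let $\Gamma$ be the graph of $\hat\psi:E\to E^{(r)}$. By \eqref{eq:degree}, the degree
of $L_r(E)$ on $\Gamma$ is the integer $\varphi+\hat\varphi$. The differential of
$\varphi$ is zero. As $E$ is ordinary, $\hat\varphi$ is separable. So this integer
acts non-trivially on the tangent space of $E$, and it is prime to $p$.
\end{proof}

\subsection{The main theorem}

\begin{df}\label{df:adapted}
Let $B$ be a base curve and $D$ be a modulus on $B$. An elliptic curve $E$ over
$k(B)$ is said to be \emph{adapted to $D$} if its $j$-invariant is transcendental
over $k$ and if there exist:
\begin{itemize}
\item a finite surjective morphism of base curves $c:B'\to B$, of degree prime to $p$;
\item an open subset $U'$ of $B'$ containing $D'=D\times_BB'$, and an elliptic curve
$\cE$ over $U'$ with generic fibre $E_{k(B')}$;
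\item a supersingular elliptic curve $E_0$ over $k$ and an isomorphism of elliptic
curves $\cE\times_{U'}D'\simeq E_0\times_kD'$ over $D'$.
\end{itemize}
\end{df}

The cover $c$ will be needed only for the unirational example in characteristic $2$.
Everywhere else it is the identity.

\begin{ex}\label{ex:exist}
For any $B$ and $D$, there is an elliptic curve adapted to $D$ with $B'=B$.

Indeed, there exists a supersingular elliptic curve $E_0$ over $\FF_p$
(\cite[Th. 4.1]{Wat}). Let $j_0$ be its invariant and $(a_i)$ be the five coefficients
of a Weierstrass equation. Let $R$ be the semi-local ring of $B$ at $D$ and
$I\subset R$ be the ideal of $D$. For any $(f_i)\in I^5$, the coefficients $(a_i+f_i)$
define an elliptic curve over $R$ whose restriction to $D$ is $E_0\times D$. As $I$ is
infinite, $I^5$ is Zariski dense in $k(B)^5$. So we can choose the $f_i$ in such a way
that the invariant $j$ differs from $j_0$. Then $j-j_0$ is a non-zero function which
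vanishes on $D$, and it is transcendental over $k$.
\end{ex}

\begin{num}
Let $A$ be an abelian surface over $k(B)$. A \emph{model} of $A$ is a smooth projective
connected threefold $X$ over $k$, equipped with a morphism $X\to B$ whose generic fibre
is $A$. Models exist by resolution of singularities.
\end{num}

\begin{thm}\label{thm:main}
Let $D$ be a modulus on a base curve $B$, and $E$ be an elliptic curve adapted to $D$.
Let $n\geq 1$, $r=2n+2$, and let $X$ be a model of $A_r(E)$.

Then there exists a surjective homomorphism
$$
\rho:CH^2(X)\longrightarrow\Pic(B,D)/p^n.
$$
\end{thm}

\begin{proof}
We use the notations of Definition \ref{df:adapted} and let $\delta$ be the degree
of $c$.

\medskip
\noindent\underline{Construction of a map on $K_0(X)$}.
The scheme $\cA=A_r(\cE)$ is quasi-projective over $k$. We write $L_r(\cE)$ as the
quotient of two very ample line bundles, which define immersions of $\cA$ in projective
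spaces $\PP$ and $\PP'$. As $\cA$ is proper over $U'$, it is a closed subscheme of
$U'\times\PP\times\PP'$. The generic fibre of $\cA$ is $A_r(E)_{k(B')}$, and it maps
to $X$. Let $Y$ be the closure of its image in
$$
X\times B'\times\PP\times\PP',
$$
with the reduced structure. It is an integral projective scheme with the following
properties:
\begin{enumerate}
\item[(i)] The projection $\pi:Y\to B'$ is flat, with generic fibre $A_r(E)_{k(B')}$.
\item[(ii)] The projection $g:Y\to X$ is a morphism of $B$-schemes.
\item[(iii)] There is a $U'$-morphism $h:\pi^{-1}(U')\to\cA$, and the line bundle
$L=\cO(1,-1)$ on $Y$ extends $h^*L_r(\cE)$.
\end{enumerate}
The restriction of $L$ to $Y_{D'}$ is the pullback of $L_r(E_0)$ along the composite
$$
Y_{D'}\xrightarrow{\ h\ }\cA\times_{U'}D'\simeq A_r(E_0)\times_kD'
\longrightarrow A_r(E_0).
$$
By the first case of Lemma \ref{lm:fibres}, the class $\xi=[L]-1$ satisfies the
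hypothesis of Proposition \ref{prop:gysin} for the modulus $D'$ and for $N=p^n$. Since
$\delta$ is prime to $p$, we can define
$$
\rho_0=\delta^{-1}\,c_*\circ\rho_\xi\circ g^*:K_0(X)\longrightarrow\Pic(B,D)/p^n.
$$

\medskip
\noindent\underline{Computation on the fibres}.
The morphism $c$ is generically \'etale, as its degree is prime to $p$. The invariant of
$E$ is not constant, and there are only finitely many supersingular invariants. Hence we
can find a dense open subset $U$ of $B-D$ such that:
\begin{itemize}
\item $E$ extends to an elliptic curve $E_U$ over $U$ with ordinary fibres, and
$X_U=A_r(E_U)$;
\item $c$ is \'etale over $U$, and the restriction of $(Y,L)$ to $c^{-1}(U)$ is the base
change of $(X_U,L_r(E_U))$, with $g$ as the projection.
\end{itemize}

Let $b$ be a closed point of $U$, and $\cF$ be a coherent sheaf on the fibre
$X_b=A_r(E_b)$. As $X$ is regular, $\cF$ is a perfect complex on $X$. As $g$ is \'etale
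over $X_U$, the derived pullback of $\cF$ to $Y$ is the direct sum of the sheaves
$\cF\otimes_{k(b)}k(b')$ on the fibres $Y_{b'}$, for $b'$ above $b$. Put
$$
e(\cF)=\chi\big(X_b,\cF\otimes L_r(E_b)\big)-\chi(X_b,\cF),
$$
where dimensions are taken over $k(b)$. Formula \eqref{eq:vertical} gives
$\rho_\xi(g^*\cF)=e(\cF)\sum_{b'}[b']$. The sum of the degrees $[k(b'):k(b)]$ is
$\delta$. Therefore
\begin{equation}\label{eq:rho}
\rho_0(\cF)=e(\cF)\cdot[b].
\end{equation}
The integer $e(\cF)$ is zero if $\cF$ has finite support. If $\cF=\cO_Z$ for an integral
curve $Z\subset X_b$, it is the degree of $L_r(E_b)$ on $Z$.

\medskip
\noindent\underline{Passage to the Chow group}.
Let $\Phi\subset K_0(X)$ be the subgroup generated by the classes of closed points. The
rule $Z\mapsto[\cO_Z]$ defines a surjection $CH_0(X)\to\Phi$ and a homomorphism
$CH_1(X)\to K_0(X)/\Phi$ (\cite[Ex. 15.1.5]{Ful}). Every zero-cycle on the smooth variety
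$X$ is rationally equivalent to one supported in the dense open subset $X_U$. By
\eqref{eq:rho}, $\rho_0$ vanishes on $\Phi$. It thus induces a homomorphism $\rho$ on
$CH_1(X)=CH^2(X)$.

For any closed point $b$ of $U$, the field $k(b)$ is algebraic over $\FF_p$ and $E_b$ is
ordinary. The second case of Lemma \ref{lm:fibres} provides a curve $\Gamma_b\subset X_b$
such that $\rho(\Gamma_b)=a_b\cdot[b]$, with $a_b$ prime to $p$. So $[b]$ belongs to the
image of $\rho$. These classes generate $\Pic(B,D)$ by Paragraph \ref{num:pic}.
\end{proof}

\begin{rem}
The assumption that $k$ is algebraic over $\FF_p$ is essential only for the last step. The
curve $\Gamma_b$ is obtained from a finite field of definition of $E_b$, and its
construction does not extend to the generic fibre.
\end{rem}

\begin{cor}\label{cor:finite}
There exists a smooth projective geometrically connected threefold $X$ over $\FF_p$ such
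that, for every algebraic extension $k$ of $\FF_p$, the additive group of $k$ is a quotient
of $CH^2(X_k)/p$.
\end{cor}

\begin{proof}
Take $B=\PP^1$ over $\FF_p$, $D=2\cdot(0)$ and $n=1$. Choose $E$ as in Example
\ref{ex:exist} and a model $X$ of $A_4(E)$. The hypotheses of the theorem are preserved by
extension of scalars to $k$, and $\Pic(\PP^1_k,D)\simeq\ZZ\oplus k$.
\end{proof}

\section{Unirational threefolds}

From now on, $k=\Fbar$.

\subsection{The examples}

\begin{num}\label{num:examples}
Let $B=\PP^1$, with coordinate $t$. We define an elliptic curve $E_1$ over $k(t)$, with
non-constant invariant, and a point $v$ of $B$.
\begin{itemize}
\item If $p$ is odd, $E_1$ is the Legendre curve $y^2=x(x-1)(x-t)$, and $v\in k-\{0,1\}$ is
a value of $t$ for which this curve is supersingular.
\item If $p=2$, $E_1$ is the curve $y^2+xy+ty=x^3$, and $v=\infty$.
\end{itemize}
Given $e\geq 1$, we choose an integer $a$ such that $p^a\geq 3e$ and we put $E=E_1^{(a)}$.
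\end{num}

\begin{lm}\label{lm:adapted}
The elliptic curve $E$ is adapted to the modulus $D=e\cdot(v)$.
\end{lm}

\begin{proof}
If $p$ is odd, we take $B'=B$. The curve $E$ is the Legendre curve of parameter $t^{p^a}$.
This function is equal to the constant $v^{p^a}$ on $D$, and the corresponding curve is
supersingular.

If $p=2$, we take the cover of degree $3$ given by $t=s^{-3}$, so that $D'$ is defined by
$s^{3e}=0$. In the coordinates $s^2x$ and $s^3y$, the equation of $E_1$ becomes
$y^2+sxy+y=x^3$. Hence that of $E$ becomes
$$
y^2+s^{2^a}xy+y=x^3.
$$
Over $D'$, this is the constant supersingular curve $y^2+y=x^3$.
\end{proof}

\begin{lm}\label{lm:rational}
For any $r\geq 0$, the function field of $A_r(E)$ has a finite purely inseparable extension
which is purely transcendental over $k$.
\end{lm}

\begin{proof}
The isogeny $F^a\times F^{a+r}:E_1\times E_1\to A_r(E)$ is purely inseparable. So it is
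enough to prove that the function field $R$ of the $k(t)$-surface $E_1\times E_1$ is purely
transcendental over $k$. Its transcendence degree is $3$.

On $E_1$, put $y=zx(x-1)$ if $p$ is odd, and $y=zx$ if $p=2$. The equation of $E_1$ takes the
form
$$
t=\alpha(z)\,x+\beta(z)\,x^2,
$$
where $(\alpha,\beta)=(1+z^2,-z^2)$ in the first case and $(\alpha,\beta)=(1+z,z^{-1})$ in
the second. Let $x'$, $z'$ be the same coordinates on the second factor, and put $w=x'/x$.
Then $R=k(x,z,z',w)$. Equating the two expressions for $t$, we get
$$
\alpha(z)-w\,\alpha(z')=x\,\big(w^2\beta(z')-\beta(z)\big).
$$
Suppose the coefficient of $x$ is zero in $R$. Then $w=\alpha(z)/\alpha(z')$, and the
non-constant rational function $\beta/\alpha^2$ takes the same value at $z$ and $z'$. This
forces $R$ to have transcendence degree at most $2$, which is absurd. Thus $x$ belongs to
$k(z,z',w)$, and $R=k(z,z',w)$.
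\end{proof}

\subsection{Torsion cycles}

The next statement is a standard consequence of the method of Bloch and Srinivas. We give the
argument in order to make clear that $p$ need not be inverted.

\begin{prop}\label{prop:BS}
Let $X$ be a smooth projective unirational threefold over $k$.

Then $\Griff^2(X)$ has finite exponent, and there is an isomorphism
$$
CH^2(X)\simeq J\oplus\Griff^2(X)\oplus\ZZ^b
$$
where $J$ is a divisible group and $b$ is an integer.
\end{prop}

\begin{proof}
As $X$ is unirational, $CH_0(X_\Omega)\otimes\QQ=\QQ$ for every algebraically closed
extension $\Omega$ of $k$. By \cite[Prop. 1]{BS}, there are an integer $N\geq 1$, a point
$x$, a reduced divisor $T$ of $X$ and a cycle $Z$ supported on $T\times X$ such that
$$
N\cdot\Delta_X=N\cdot[X\times x]+Z\quad\text{in }CH_3(X\times X).
$$
Let $\Sigma$ be the disjoint union of resolutions of the components of $T$. After multiplying
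this relation by a positive integer, we may assume that $Z$ comes from $\Sigma\times X$. The
correspondence $X\times x$ acts by zero on $CH^2(X)$. So multiplication by $N$ factors as
$$
CH^2(X)\longrightarrow\Pic(\Sigma)\longrightarrow CH^2(X),
$$
and both maps are induced by correspondences.

Let $J$ be the subgroup of algebraically trivial classes, and $H=CH^2(X)/J$. The group $J$ is
generated by images of Jacobians. It is therefore divisible, and $CH^2(X)\simeq J\oplus H$.
Multiplication by $N$ on $H$ factors through the finitely generated group $\NS(\Sigma)$.
Hence the torsion subgroup of $H$ has finite exponent, and the quotient of $H$ by this
subgroup is free of finite rank.

A torsion class of $H$ is numerically trivial. Conversely, a numerically trivial class has a
numerically trivial image in $\NS(\Sigma)$. Such an image is torsion, and so is the class.
Thus the torsion subgroup of $H$ is $\Griff^2(X)$.
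\end{proof}

\begin{thm}\label{thm:unirational}
Let $n,m\geq 1$. There exists a smooth projective threefold $X$ over $k$ such that:
\begin{enumerate}
\item a finite purely inseparable extension of $k(X)$ is purely transcendental over $k$;
\item the group $W_n(k)^m$ is a quotient of $CH^2(X)$;
\item both $\Griff^2(X)$ and $CH^2(X)$ contain an infinite direct sum of copies of $\ZZ/p^n$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\tau$ be a uniformizer of $\PP^1$ at $v$. The degree zero part of
$\Pic(\PP^1,e\cdot(v))$ is a direct factor, isomorphic to the group of units of
$k[\tau]/(\tau^e)$ with constant term $1$. By the Artin--Hasse decomposition
(\cite[chap. V]{Ser}), this group is
$$
\prod_{1\leq i<e,\ p\nmid i}W_{n_i}(k),
$$
where $n_i$ is the least integer such that $ip^{n_i}\geq e$. We choose $e$ so large that at
least $m$ of the $n_i$ are greater than or equal to $n$. Then $W_n(k)^m$ is a quotient of
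$\Pic(\PP^1,e\cdot(v))/p^n$.

Let $E$ be the curve of Paragraph \ref{num:examples} and $X$ be a model of $A_{2n+2}(E)$.
Point (1) is Lemma \ref{lm:rational}. Point (2) follows from Lemma \ref{lm:adapted} and
Theorem \ref{thm:main}.

By (2), the group $p^{n-1}CH^2(X)/p^nCH^2(X)$ maps onto $p^{n-1}W_n(k)\simeq k$, so it is
infinite. By Proposition \ref{prop:BS}, the group $p^{n-1}\Griff^2(X)/p^n\Griff^2(X)$ is
infinite too. As $\Griff^2(X)$ has finite exponent, it is a direct sum of cyclic groups.
Infinitely many of these must have an order divisible by $p^n$. This proves (3) for
$\Griff^2(X)$, and therefore for $CH^2(X)$, which has a direct factor isomorphic to it.
\end{proof}

Every connected commutative unipotent group over $k$ is a quotient of a product of Witt groups
(\cite[chap. VII]{Ser}), hence of some $W_n^m$. So Theorem A is proved.

\subsection{Consequences}

In the following proofs, $X$ denotes the threefold of Theorem \ref{thm:unirational} for
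$n=m=1$.

\begin{cor}\label{cor:codim}
Let $\Omega$ be any algebraically closed field of characteristic $p$, and $i$, $d$ be integers
such that $2\leq i\leq d-1$.

Then there exists a smooth projective unirational variety $V$ of dimension $d$ over $\Omega$
such that $CH^i(V)/p$ and $CH^i(V)[p]$ are infinite.
\end{cor}

\begin{proof}
The map $CH^2(X)\to CH^2(X_\Omega)$ is injective, and so is its reduction modulo $p$. Indeed, a
relation over $\Omega$ is defined over a smooth $k$-algebra of finite type, and can be
specialized at a $k$-point. Put $V=X_\Omega\times\PP^{d-3}$. By the projective bundle formula,
$CH^2(X_\Omega)$ is a direct factor of $CH^i(V)$.
\end{proof}

\begin{cor}\label{cor:insep}
Let $K$ be a finitely generated field of transcendence degree $3$ over $k$.

Then there exists a smooth projective threefold $V$ over $k$, whose function field is a finite
purely inseparable extension of $K$, such that $CH^2(V)/p$ and $CH^2(V)[p]$ are infinite.
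\end{cor}

\begin{proof}
The field $K$ is the function field of a hypersurface in $\PP^4$, say of degree $d$. We project
this hypersurface to $\PP^3$, from an outside point if $p\nmid d$ and from one of its smooth
points if $p\mid d$. The degree of the projection is $d$ or $d-1$ respectively. Thus $K$ is a
finite extension, of degree $\delta$ prime to $p$, of a purely transcendental field $R$.

By Theorem \ref{thm:unirational}, we can identify $R$ with a field lying between $k(X)$ and
$k(X)^{1/q}$, for some power $q$ of $p$. The field $k(X)^{1/q}$ is the function field of a
smooth projective threefold $X'$ which is isomorphic to $X$ as a scheme, and so has the same
Chow groups. The ring $K'=K\otimes_Rk(X')$ is a field. It is purely inseparable over $K$ and
has degree $\delta$ over $k(X')$.

Let $V$ be a resolution of the normalization of $X'$ in $K'$, and $f:V\to X'$ be the
projection. As $f_*f^*=\delta$, the map $f^*$ is injective on $CH^2(X')/p$ and on
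$CH^2(X')[p]$.
\end{proof}

\section{Duality and closed fibres}

In this section, we assume $p\geq 5$.

\subsection{Definition of the motive}

\begin{num}
For a $k$-scheme $S$, we let $DM(S)$ be the homotopy category of modules over the motivic
cohomology spectrum with coefficients in $\FF_p$ (\cite{Spi}), and $\unit$ be its unit object.
These categories are idempotent complete. They have the six operations and satisfy
localization, purity for smooth closed pairs, and continuity (\cite{Spi}, \cite{CD}). The
motive of a smooth projective $S$-scheme is strongly dualizable, and Chow motives over $k$ with
coefficients in $\FF_p$ form a full subcategory of $DM(k)$.

As $p\geq 5$, the symmetric square and the exterior powers $\Lambda^j$ for $j\leq 4$ are defined
by the usual idempotents. They commute with pullbacks and satisfy the usual formulas for a
direct sum. We write $\dim P\in\FF_p$ for the trace of the identity of a strongly dualizable
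object $P$ of $DM(k)$.
\end{num}

\begin{num}
Let $S_0=\PP^1_k-\{0,1,\infty\}$ and let $\cE$ be the Legendre curve over $S_0$. The zero
section and its Gysin morphism give decompositions
$$
M_{S_0}(\cE)=\unit\oplus H\oplus\unit(1)[2],\qquad
M_{S_0}(\cE^{(2)})=\unit\oplus H'\oplus\unit(1)[2].
$$
The isogeny $F^2$ induces a morphism $H\to H'$. By duality, it corresponds to a morphism
$\gamma$, which we complete to a distinguished triangle
$$
\unit\xrightarrow{\ \gamma\ }H^\vee\otimes H'\longrightarrow C\longrightarrow\unit[1].
$$
\end{num}

\begin{df}
We put $M=\Lambda^4C$. It is a strongly dualizable object of $DM(S_0)$.
\end{df}

\subsection{Computation of the fibres}

\begin{lm}\label{lm:ordinary}
Let $s$ be a closed point of $S_0$. Then $M_s=0$ if and only if the elliptic curve $\cE_s$ is
ordinary.
\end{lm}

\begin{proof}
We put $E=\cE_s$ and omit the index $s$. Recall that homomorphisms of elliptic curves act
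additively on the middle parts of their motives. By the Lefschetz formula, an endomorphism $u$
of $E$ has trace $-(u+\hat u)$ on $H$.

If $E$ is supersingular, $F^2$ is divisible by $p$. Hence $\gamma=0$ and $\unit[1]$ is a direct
factor of $C$. Then $\Lambda^4(\unit[1])=\unit[4]$ is a direct factor of $M$, and $M\neq 0$.

Suppose $E$ is ordinary. As in the proof of Lemma \ref{lm:fibres}, there is an isogeny
$\psi:E^{(2)}\to E$ such that $\psi F^2$ has a trace $a$ prime to $p$. Its degree is divisible by
$p$, and $F^2\psi$ has the same trace and the same degree. Thus $a^{-1}\psi F^2$ and
$a^{-1}F^2\psi$ induce idempotents of $H$ and $H'$. Let
$$
H=P\oplus Q,\qquad H'=P'\oplus Q'
$$
be the decompositions into image and kernel. The four factors have dimension $-1$, and $F^2$
induces an isomorphism from $P$ to $P'$.

We claim that $\Sym^2H\simeq\unit(1)[2]$. The symmetric square of the curve $E$ is a projective
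line bundle over $E$. As $2$ is invertible, we get
$$
\Sym^2M(E)\simeq M(E)\otimes M(\PP^1).
$$
The endomorphism ring of this motive is finite, because the Chow groups modulo $p$ of the surface
$E\times E$ are finite. So the Krull--Schmidt theorem applies to it. Expanding both sides and
cancelling the common factors proves the claim.

In particular, the motive
$$
\Sym^2H=\Sym^2P\oplus(P\otimes Q)\oplus\Sym^2Q
$$
is indecomposable. Its middle factor has dimension $1$, so it is non-zero. Hence
$\Sym^2P=\Sym^2Q=0$. In other words, the symmetry is $-1$ on the tensor squares of $P$ and $Q$.
The same holds for $P'$, $Q'$ and for the duals. Consequently,
$$
H^\vee\otimes H'=N_1\oplus N_2\oplus N_3\oplus N_4,\qquad N_1=P^\vee\otimes P',
$$
where the symmetry is $+1$ on each $N_i\otimes N_i$. Thus $\Lambda^jN_i=0$ for $2\leq j\leq 4$.

Through the isomorphism $P\simeq P'$, the component $\gamma_1:\unit\to N_1$ of $\gamma$ is the
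coevaluation of $P$. It has a retraction, because $\dim P\neq 0$. Write $N_1=\unit\oplus N'$.
Then $N'$ is a direct factor of $\Lambda^2N_1=0$. So $\gamma_1$ is an isomorphism and
$C\simeq N_2\oplus N_3\oplus N_4$. Finally,
$$
M\simeq\bigoplus_{i+j+l=4}\Lambda^iN_2\otimes\Lambda^jN_3\otimes\Lambda^lN_4=0,
$$
since one of $i$, $j$, $l$ is at least $2$ in each term.
\end{proof}

The following lemma combines strong duality with the Gysin triangle.

\begin{lm}\label{lm:specialization}
Let $T$ be a smooth $k$-scheme of dimension $1$, $i$ be the immersion of a closed point and $j$
be the complementary open immersion. Let $N$ be a strongly dualizable object of $DM(T)$.

If $j^*N=0$, then $i^*N=0$.
\end{lm}

\begin{proof}
As $N$ is strongly dualizable, $N\otimes j_*\unit\simeq j_*j^*N=0$. Localization and purity give
the Gysin triangle
$$
\unit(-1)[-2]\longrightarrow\unit\longrightarrow i^*j_*\unit\longrightarrow\unit(-1)[-1]
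$$
in $DM(k)$. Its first arrow belongs to $CH^1(\Spec k)/p=0$. So $\unit$ is a direct factor of
$i^*j_*\unit$, and $i^*N$ is a direct factor of $i^*(N\otimes j_*\unit)=0$.
\end{proof}

\begin{thm}\label{thm:fibres}
Let $S\subset S_0$ be the complement of the finite set of supersingular points.

Then $M_s=0$ for every closed point $s$ of $S$, whereas $M_\Omega\neq 0$ for every field
extension $\Omega$ of $k(S)$.
\end{thm}

\begin{proof}
The first assertion is contained in Lemma \ref{lm:ordinary}.

Suppose $M_\Omega=0$. The object $M$ is compact. By continuity, its identity is already zero over
a subalgebra of $\Omega$ of finite type over $k(S)$. Taking a residue field of this algebra, we
find a finite extension $K$ of $k(S)$ such that $M_K=0$.

Let $T$ be the normalization of $S_0$ in $K$. It is smooth over $k$, and $T\to S_0$ is finite and
surjective. By continuity again, $M_T$ vanishes outside a finite set. Choose a point of $T$ above
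a supersingular point $s$ of $S_0$. Lemma \ref{lm:specialization}, applied to a small
neighbourhood of this point, shows that $M_s=0$. This contradicts Lemma \ref{lm:ordinary}.
\end{proof}

\end{document}
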